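\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem*{theorem}{Theorem}

\title[Two saddle-nodes and a Cherry flow]{Interaction of two saddle-nodes with a Cherry flow:\\ no uniform bound for limit cycles on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Hilbert's sixteenth problem asks for a bound on the number of limit cycles of a planar polynomial vector field in terms of its degree. The same question arises for trigonometric polynomial vector fields on the 2-torus, which describe pairs of coupled phase oscillators. Here it is shown that on the torus there is no such bound: there is a single degree for which the number of limit cycles, and even of attracting ones, can be arbitrarily large. The examples come from a Cherry flow whose gap issues from one saddle-node and, after many revolutions, falls into another. Repeated passages near two weakly non-resonant saddles make the transit map oscillate, and slow passage through the two saddle-nodes turns the oscillations into limit cycles. The mechanism is robust under perturbation of a 13-parameter family.
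\end{abstract}
\noindent{\bf Keywords}: limit cycle; Hilbert's sixteenth problem; Cherry flow; saddle-node; coupled oscillators.\\
\noindent{\bf MSC}: 34C07, 37E35, 37G15

\section{Introduction}

A limit cycle of a flow on a surface is an isolated periodic orbit. The second part of Hilbert's sixteenth problem, in its existential form, asks whether the number of limit cycles of a planar polynomial vector field is bounded in terms of the degree \cite{I,R,Sm}. On the torus $\T^2=\R^2/\Z^2$ the role of the polynomial vector fields is played by
\begin{equation}
\dot x=A(x,z),\qquad \dot z=B(x,z),\label{eq:trig}
\end{equation}
with $A,B$ real trigonometric polynomials of degree at most $d$. These are the equations of two coupled phase oscillators with finitely many harmonics. We ask whether their number of limit cycles is bounded in terms of $d$.

The nearest algebraic problems have a positive answer. The overdamped Josephson junction with periodic forcing is a Riccati equation, so it has a M\"obius return map and at most two limit cycles. Yakobson \cite{Y} bounded the number of periodic orbits of a circle diffeomorphism given by a trigonometric polynomial, in terms of the degree and independently of the period. On the sphere, Kotova and Stanzo \cite{KS} showed that a pair of connected saddle-nodes (``lips'') can generate any given number of limit cycles, but the number depends on the choice of family; a recent preprint \cite{HA} obtains a uniform bound for each generic smooth family.

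In the other direction, Shilin \cite{Sh} proved that Baire-generic families of circle diffeomorphisms with non-constant rotation number have unbounded numbers of periodic orbits. By suspension the same occurs for flows on the torus. A statement about a residual set of families does not apply to a prescribed finite-dimensional one such as \eqref{eq:trig}, however, as Yakobson's theorem illustrates. We know of no previous answer for \eqref{eq:trig}.

The purpose of this paper is to show that the answer is negative.

\begin{theorem}
There is an integer $d$ such that, for every $m$, some vector field \eqref{eq:trig} of degree at most $d$ has at least $m$ limit cycles.

More precisely, there are smooth vector fields $X_0,\dots,X_{13}$ on $\T^2$ with the following property. If $Y_0,\dots,Y_{13}$ are real-analytic and sufficiently close to them in the $C^\infty$ topology, then the number of limit cycles is unbounded on a compact subset of the affine family $Y_0+\operatorname{span}(Y_1,\dots,Y_{13})$.
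\end{theorem}

The first statement follows from the second by taking for $Y_j$ a partial sum of the Fourier series of $X_j$. We do not estimate $d$.

Our starting point is the analysis by Baesens and MacKay \cite{BM} of two coupled saddle-nodes on invariant circles. They separate the torus into a box containing the equilibria, where the dynamics is governed by two slow passages of durations about $\pi/\sqrt{\mu_j}$, and the rest, which is summarised by transit maps. Arbitrarily small changes of the parameters $\mu_j$ give any desired relation between the two durations, and Cherry flows of high winding appear nearby. We use the same separation, with the two saddle-nodes in series rather than in parallel. The difference of the durations then lets us compose the transit map with an arbitrary increasing affine map; this step is the lips mechanism of \cite{KS}. What is new is that the transit is made to follow the gap of a Cherry flow \cite{C} for many revolutions. In this way one fixed family contains transit maps that cross a straight line arbitrarily often. The rapid decay of such gaps is classical \cite{MSMM,V}, but we prove the estimates that we need.

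We fix some terminology. The {\em ratio} of a saddle with eigenvalues $-\lambda_s<0<\lambda_u$ is $\rho=\lambda_s/\lambda_u$. An elementary saddle-node has two hyperbolic sectors, divided by its {\em centre separatrix}, and one {\em node sector}. We call it attracting or repelling according to the sign of its non-zero eigenvalue. Transverse sections are oriented from left to right as seen from the flow, so all transition maps are increasing. The length of an arc $I$ is $|I|$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\section{Model system}\label{sec:model}

\subsection{Blocks}

We build a smooth vector field by stacking horizontal annuli, called blocks, in each of which the field is $\partial_z$ near the boundary. There are five kinds.

A {\em shear block} has field $\partial_z+a\varphi(z)\partial_x$, with $\varphi$ a bump function of integral $1$. Its transition map from bottom to top is rotation by $a$.

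A {\em loop block} has the Hamiltonian field of $x+H(x,z)$, where $H$ is a bump that creates exactly one saddle and one centre. The saddle has ratio $1$ and a homoclinic loop around the centre. Its other two separatrices, which we call incoming and outgoing, reach the bottom and the top. All other orbits from the bottom reach the top, and the transition map extends to a homeomorphism. The loop can be put on either side. Orbits entering near the incoming separatrix pass the saddle twice if they are on the side of the loop, and once otherwise.

A {\em Cherry block} contains a source and a saddle $S_1$, which we take to have ratio $1$. One stable separatrix of $S_1$ comes from the source and the other from the bottom. Both unstable separatrices reach the top, as do all other orbits from the bottom. The transition map thus has one jump, and omits an arc $\Gamma$ of the top.

A {\em saddle-node block} is a loop block with saddle $S_2$ and loop on the left, modified in two thin disjoint flow boxes along the loop. In flow-box coordinates $(\xi,\zeta)$ in which the loop is $\zeta=0$, replace $\partial_\xi$ by
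$$\dot\xi=A_0(\xi,\zeta),\qquad \dot\zeta=\mp B_0(\xi,\zeta)\,\zeta .$$
Here $A_0>0$ except at the origin, $(A_0,B_0)=(\xi^2+\zeta^2,1)$ near the origin, and $(A_0,B_0)=(1,0)$ near the boundary of the box. Use the minus sign in the first box along the loop and the plus sign in the second. This makes an attracting saddle-node $Q_-$ and a repelling one $Q_+$, whose centre separatrices coincide. One unstable separatrix of $S_2$ goes into the interior of the node sector of $Q_-$, and one stable separatrix comes from the interior of the node sector of $Q_+$.

We put the saddle-node block directly above the Cherry block, so that the right-hand unstable separatrix of $S_1$ is the incoming separatrix of $S_2$. We make the two boxes so thin that, of the orbits entering the block, only those from $\Gamma$ can meet them. Then the transition map through this pair of blocks still has just one jump. It omits an arc whose right end is on the outgoing separatrix of $S_2$. The points just to the left of this end come from the node sector of $Q_+$, after one passage near $S_2$.

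A {\em contracting block} has no equilibria. We put it above the saddle-node block, and choose its transition diffeomorphism to have derivative $e^{-r}$ on a neighbourhood of the closure of the complement of the omitted arc. The constant $r$ is fixed in subsection~\ref{sec:first}.

Starting from the circle $\Sigma=\{z=0\}$, the order of the blocks is: shear $a_1$; loop block with saddle $P$; shear $a_2$; loop block with saddle $N$; shear $a_3$; Cherry block; saddle-node block; contracting block. The loops of $P$ and $N$ are on the right. We denote the bottom of the Cherry block by $\Sigma'$.

The resulting field depends affinely on $u=-(a_1,\ a_1+a_2,\ a_1+a_2+a_3)$, and we write it as
$$X_u=X_0+u_1X_1+u_2X_2+u_3X_3.$$
We restrict $u$ to a large cube $\mathcal U$, specified in Appendix B.

\subsection{Unfolding parameters}

For a vector field near $X_u$ consider the following ten quantities:
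\begin{itemize}
\item $\rho_P-1,\ \rho_N-1,\ \rho_1-1,\ \rho_2-1$, where the $\rho$ are the ratios of $P,N,S_1,S_2$;
\item $\mu_-,\mu_+$, the minimum of $\dot\xi$ on the curve $\dot\zeta=0$ near $Q_-,Q_+$ respectively, so that the saddle-node survives when $\mu_\pm=0$ and disappears when $\mu_\pm>0$;
\item the splittings $\sigma_P,\sigma_N$ of the two homoclinic loops;
\item the splitting $\sigma_Q$ between local centre manifolds of $Q_-$ and $Q_+$, continued by the flow (when $\mu_\pm=0$ this is the splitting of the centre separatrices);
\item the splitting $b$ of the connection from $S_1$ to $S_2$, positive when the separatrix of $S_1$ passes on the left.
\end{itemize}
Denote them collectively by $\Theta\in\R^{10}$, so $\Theta(X_u)=0$. By the stable and centre manifold theorems, in a smooth family $\Theta$ is a $C^1$ function of the parameters, and this function changes little in $C^1$ when the family changes little.

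Choose $X_4,\dots,X_9$ supported near the six equilibria concerned, each changing the corresponding one of the first six quantities at non-zero rate. Choose $X_{10},\dots,X_{13}$ to be transverse pushes supported near regular points of the four connections. The derivative of $\Theta$ in these ten directions is triangular with non-zero diagonal, and is independent of $u$.

Now let $Y_0,\dots,Y_{13}$ be close to $X_0,\dots,X_{13}$. By the inverse function theorem, for each $u\in\mathcal U$ and each small $v\in\R^{10}$, their affine family contains a field close to $X_u$ with $\Theta=v$. It depends continuously on $(u,v)$, and $\Theta$ is a submersion there. We denote by $Y(u,\delta,b)$ the field so obtained with
\begin{equation}
\rho_P=1+\delta,\qquad \rho_N=1-\delta,\qquad \rho_1=\rho_2=1,\qquad \mu_\pm=\sigma_P=\sigma_N=\sigma_Q=0,\label{eq:constraints}
\end{equation}
and with the given value of $b$. Here $\delta$ and $b$ are small and positive.

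\section{The Cherry flow}

\subsection{First steps}\label{sec:first}

Consider $Y(u,\delta,b)$. The transition from $\Sigma$ to $\Sigma'$ extends to a homeomorphism $h$, because the two loops persist. It is singular at two points $p,n\in\Sigma$, which correspond to the incoming separatrices of $P$ and $N$.

On $\Sigma'$, the stable separatrices of $S_1$ and $S_2$ bound a short arc, the {\em window}. Orbits entering the window pass to the right of $S_1$ and the left of $S_2$, and go into $Q_-$. All orbits starting outside the closed window reach $\Sigma$, where they omit an arc $V$. We denote the right end of $V$ by $R$. We also use the word window for its preimage in $\Sigma$ under $h$.

To have a map defined all round the circle, we extend the transition from $\Sigma'$ to $\Sigma$ continuously into the two halves of the window, with slope $e^{-r}$ on each. This leaves one jump, at the midpoint. Let $f:\Sigma\to\Sigma$ be the composition of $h$ with the extended transition. It agrees with the return map outside the closed window. It is strictly increasing, has a single jump at a point $c$, and omits an arc $V_0\subset V$. We take $V_0$ to be closed. Its right end $R_0$ is at distance $O(b)$ from $R$. The inverse of $f$ extends to a continuous non-decreasing circle map $G$ of degree one, with $G(V_0)=\{c\}$.

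The transition past a saddle of ratio $\rho$ behaves like $s\mapsto s^\rho$, in the sense made precise in Appendix A. Let $\operatorname{d}(x)$ be the distance from $x$ to $\{p,n\}$. Since $\rho_1=\rho_2=1$, there is $K\ge1$ such that, wherever $f'$ is defined,
\begin{equation}
K^{-1}\operatorname{d}(x)^{K\delta}\le e^{r}f'(x)\le K\operatorname{d}(x)^{-K\delta}.\label{eq:crude}
\end{equation}
To see this, multiply the estimates for the successive blocks. For the block of $N$, use that the transition through the block of $P$ maps an arc of length $s$ to one of length at least a constant times $s^2$.

The constant $K$ depends only on the loop, Cherry and saddle-node blocks. In particular it is independent of $r$, provided that the $Y_j$ are taken close enough to the $X_j$ after $r$ has been chosen. We fix $r=200\log(32K)$, and then fix $Y_0,\dots,Y_{13}$.

From now on $M$ is a large integer, and constants in $O(\cdot)$ and $\asymp$ are independent of $M$. Let $\alpha=(\sqrt5-1)/2$, with denominators $q_0=q_1=1$, $q_{k+1}=q_k+q_{k-1}$. We put
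\begin{equation}
T_i=q_{10i},\qquad \tau=q_{40M+5}-1,\qquad \delta=M^{-3},\qquad b=e^{-0.8\,r\tau}.\label{eq:choices}
\end{equation}
Note that $T_{i+1}\ge100\,T_i$ and $10\,T_{4M}<\tau<T_{4M+1}$. We will obtain at least $M-2$ limit cycles, for infinitely many $M$.

\subsection{Placing the singular points}\label{sec:place}

For $i\ge1$ let
$$e_i=+1\ \text{ if } i\equiv0,1\pmod 4,\qquad e_i=-1\ \text{ if } i\equiv2,3\pmod4,$$
and put
$$\theta_P=\sum_{e_i=+1}\alpha^{10i+1},\qquad \theta_N=\alpha+\sum_{e_i=-1}\alpha^{10i+1}.$$
In Appendix B we show that $u\in\mathcal U$ can be chosen so that there is a continuous non-decreasing map $\Pi:\Sigma\to\R/\Z$ of degree one with
\begin{equation}
\Pi\circ G=\Pi-\alpha,\qquad \Pi(V_0)=0,\qquad \Pi(p)=\theta_P,\qquad\Pi(n)=\theta_N,\qquad \Pi(c)=-\alpha.\label{eq:semi}
\end{equation}
We make such a choice for each $M$, and call the resulting vector field $Y^{M}$.

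None of $\theta_P,\theta_N,-\alpha$ equals $t\alpha$ modulo $1$ for an integer $t\ge0$ (Appendix C). Thus the {\em gaps} $V_t=f^t(V_0)$, $t\ge0$, are disjoint closed arcs, ordered like the points $t\alpha$, and contain none of $p,n,c$. We denote the right end of $V_t$ by $R_t$, and say that $V_s$ is {\em earlier} than $V_t$ if $s<t$.

Call $t$ a {\em left record} for one of the points $p,n,c$ if the arc going rightwards from $V_t$ to that point contains no earlier gap. Right records are defined using the arc going leftwards. A {\em record} is a left or right record for any of the three points. Let
$$s_i=\sum_{j<i,\ e_j=+1}T_j\quad\text{if }e_i=+1,\qquad\qquad s_i=1+\sum_{j<i,\ e_j=-1}T_j\quad\text{if }e_i=-1,$$
so that $s_i\le T_i/50$. The following facts are proved in Appendix C.
\begin{enumerate}
\item[(a)] If $V_t$ is the earliest gap in an arc that contains another gap $V_{t'}$, then $t\le\frac{18}{19}t'$. In particular there are $O(M)$ records up to time $\tau$.
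\item[(b)] The records for $c$ are the times $q_k-1$.
\item[(c)] The left records for $p$ are the $s_i$ with $e_i=+1$. The left records for $n$ are $0$ and the $s_i$ with $e_i=-1$. The earliest gap between $V_{s_i}$ and the corresponding point $p$ or $n$ is $V_{s_i+T_i}$.
\end{enumerate}
By the choice of $\tau$, we have $s_i<\tau$ precisely for $i\le4M+2$.

\subsection{Sizes of the gaps}

We show that for $M$ large and $t\le2T_{4M+2}$, every arc $U$ that contains $V_t$ and is disjoint from the interiors of the earlier gaps satisfies
\begin{equation}
\tfrac12e^{-1.01\,rt}\le|U|\le e^{-0.99\,rt}.\label{eq:size}
\end{equation}
In particular this holds for $U=V_t$.

First, by \eqref{eq:crude} and Appendix D, the image of $f$ has length at most $32Ke^{-r}$, so $|V_0|\ge\frac12$. This gives \eqref{eq:size} for $t=0$. We proceed by induction on $t$.

Let $U_k=G^{t-k}(U)$ for $0\le k\le t$. Since $U$ avoids the interiors of the earlier gaps, $f$ maps the interior of $U_k$ homeomorphically onto that of $U_{k+1}$, and $U_k\supset V_k$. Let $d_k$ be the maximum of $\operatorname{d}$ on $U_k$. Averaging \eqref{eq:crude} as in Appendix D gives
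\begin{equation}
\left|\log\frac{|U_{k+1}|}{|U_k|}+r\right|\le\log(16K)+K\delta\log\frac1{d_k}.\label{eq:step}
\end{equation}

To bound $d_k$ below, let $\ell_k$ be the distance from $k\alpha$ to $\{\theta_P,\theta_N\}$ in $\R/\Z$. If $6/\ell_k<k$, then by \eqref{eq:dense} there is on each side of $V_k$ a gap of time at most $6/\ell_k$ that separates it from $p$ and $n$. In any case $d_k\ge|V_k|/2$. So by the induction hypothesis
$$\log\frac1{d_k}\le\log4+2r\min(k,6/\ell_k).$$
The points $k\alpha$, $0\le k<t$, are at least $1/(3t)$ apart by \eqref{eq:dioph}. Hence
$$\sum_{k<t}\min(k,6/\ell_k)=O(t\log2t).$$
The sum over $k<t$ of the right-hand sides of \eqref{eq:step} is therefore at most $t\log(32K)+O(\delta t\log 2t)$. Since $\log(32K)=r/200$ and $\delta\log2t=O(M^{-2})$, this is at most $rt/100$ for $M$ large. As $\frac12\le|U_0|\le1$, we obtain \eqref{eq:size}.

We draw four consequences.

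Firstly, by (a), if $t\le\tau$ and $V_s$ is the earliest gap in an arc containing $V_t$, with $s<t$, then
\begin{equation}
|V_t|\le2e^{-0.03\,rt}\,|V_s|.\label{eq:ratio}
\end{equation}

Secondly, $p,n,c$ are separated from each other by gaps of bounded time, so their mutual distances are bounded below independently of $M$. Hence $h$ is uniformly bi-Lipschitz near $c$, and both halves of the window in $\Sigma$ have length $\asymp b$.

Thirdly, this separation allows us to refine \eqref{eq:crude}. Let $a_p(x)$ and $a_n(x)$ be the lengths of the arcs going rightwards from $x$ to $p$ and $n$. Orbits pass $P$ or $N$ once if they are on its left and twice if on its right, so Appendix A gives
\begin{equation}
f'\asymp a_p^{\,\delta}\ a_n^{-\delta}\ (1-a_p)^{\rho_P^2-1}\,(1-a_n)^{\rho_N^2-1}.\label{eq:fine}
\end{equation}
It also gives, outside the window,
\begin{equation}
\left|\frac{f''(x)}{f'(x)}\right|=O\left(\frac{1}{\operatorname{dist}(x,\{p,n\}\cup\text{window})}\right).\label{eq:nonlin}
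\end{equation}

Lastly, let $m_i$ be the length of the arc going rightwards from $V_{s_i}$ to $p$ (if $e_i=+1$) or $n$ (if $e_i=-1$), and put $\Delta_i=\log(|V_{s_i}|/m_i)$. By (c), we can apply \eqref{eq:size} to this arc with $t=s_i+T_i$. Using $s_i\le T_i/50$ we obtain
\begin{equation}
\tfrac12\,rT_i\le\Delta_i\le2\,rT_i\qquad(1\le i\le4M+2).\label{eq:Delta}
\end{equation}
Thus each of these gaps is much longer than its distance from the singular point that it passes, and the ratios belong to widely separated scales.

\subsection{Position relative to the window}\label{sec:window}

By (b), $\tau$ is a record for $c$, and every earlier record for $c$ is at most $0.62\,\tau$. By \eqref{eq:size}, the shortest arc containing $V_\tau$ and $c$ has length at most $e^{-0.99r\tau}$, which is $o(b)$. So {\em $V_\tau$ lies in the interior of the window}.

On the other hand, for $t\le0.62\,\tau$ we have
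\begin{equation}
|V_t|\ge\tfrac12e^{-0.63\,r\tau}=\tfrac12\,b\,e^{0.17\,r\tau}.\label{eq:big}
\end{equation}
Suppose $t<\tau$ is not a record for $c$. On each side, the earliest gap between $V_t$ and $c$ is an earlier record for $c$, so it satisfies \eqref{eq:big}. Hence the window covers less than half of that gap, and $V_t$ misses the window.

Combining this with \eqref{eq:ratio} and \eqref{eq:nonlin}, we obtain
\begin{equation}
\text{the oscillation of $\log f'$ on $V_t$ is }O(e^{-0.03\,rt})\text{ if $t<\tau$ is not a record.}\label{eq:nonrecord}
\end{equation}

\section{The limit cycles}

\subsection{Transit along the gaps}\label{sec:transit}

We now find how $f^\tau$ distorts $V_0$ near its right end. Let $I'\subset I\subset V_0$ be two arcs with right end $R_0$. Write $I_t=f^t(I)$, $I'_t=f^t(I')$ and
$$w_t=\log\frac{|I_t|}{|I'_t|}\ge0.$$
Then $w_{t+1}-w_t$ is the logarithm of the ratio of the means of $f'$ on $I_t$ and $I'_t$.

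By \eqref{eq:nonrecord}, the non-record times contribute $O(1)$ in total to these increments. At a record time we use \eqref{eq:fine}. By Appendix D, the mean of $f'$ on $I_t$ is comparable to the product obtained by replacing each of $a_p,a_n,1-a_p,1-a_n$ by its maximum on $I_t$. The last two take their maxima at $R_t$, which is common to $I_t$ and $I'_t$. Thus
$$w_{t+1}-w_t=\delta\log\frac{a_p(R_t)+|I_t|}{a_p(R_t)+|I'_t|}-\delta\log\frac{a_n(R_t)+|I_t|}{a_n(R_t)+|I'_t|}+O(1).$$
If $t$ is not a left record for $p$, then $a_p(R_t)\ge|V_t|/2$ by \eqref{eq:ratio}, and the first term is $O(1)$. The same applies to $n$. The term for $n$ at $t=0$ is also $O(1)$, because $a_n(R_0)\ge|V_1|$. So by (c), the increment is $O(1)$ at every record time other than the $s_i$, while
\begin{equation}
w_{s_i+1}-w_{s_i}=e_i\,\delta L_i+O(1),\qquad L_i=\log\frac{m_i+|I_{s_i}|}{m_i+|I'_{s_i}|}.\label{eq:pass}
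\end{equation}

We have $0\le L_i\le w_{s_i}$, there are $O(M)$ records, and $\delta=M^{-3}$. Hence, uniformly in $I$ and $I'$,
\begin{equation}
w_t=w_0\,(1+O(M^{-2}))+O(M)\qquad(0\le t\le\tau).\label{eq:first}
\end{equation}
Summing the increments gives the sharper statement
\begin{equation}
w_\tau-w_0=\delta\sum_{i=1}^{4M+2}e_iL_i+O(M).\label{eq:sum}
\end{equation}

For each odd $j$ with $M\le j\le3M$, let
$$y_j=10\,rT_j,\qquad I^j=[R_0-e^{-y_j},R_0],\qquad E_j=\log\frac{|f^\tau(I^j)|}{|I^j|}.$$
There are at least $M$ such $j$, and we denote the first and last by $j_0$ and $j_1$. Each $y_j$ is exponentially large in $M$, but $y_j=o(\tau)$. Applying \eqref{eq:first} to $I^j\subset V_0$ gives
\begin{equation}
\log\frac{|V_t|}{|f^t(I^j)|}=y_j\,(1+o(1))\qquad(0\le t\le\tau),\label{eq:depth}
\end{equation}
uniformly in $t$ and $j$ as $M\to\infty$.

Next take $j>j_0$ and apply \eqref{eq:sum} to $I=I^{j-2}$, $I'=I^j$. Then $w_0=y_j-y_{j-2}\in[0.999\,y_j,\,y_j]$ and $w_\tau-w_0=E_{j-2}-E_j$. We split the sum at $i=j$.

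For $i\le j$ we have $0\le L_i\le\Delta_i+1$. By \eqref{eq:Delta},
$$\sum_{i\le j}L_i\le2.03\,rT_j+j\le0.21\,y_j.$$
For $i>j$ we have $\Delta_i\ge5y_j$, so $m_i\le|I'_{s_i}|$ by \eqref{eq:depth}. Therefore
$$L_i=w_{s_i}+O(1)=w_0+O(y_jM^{-2})+O(M).$$
The signs satisfy $\sum_{i\le4M+2}e_i=0$ and, as $j$ is odd, $\sum_{i\le j}e_i=e_j$. Hence
$$\sum_{j<i\le4M+2}e_iL_i=-e_jw_0+o(y_j).$$
Since $M=o(\delta y_j)$, we conclude that for $M$ large
$$0.7\,\delta y_j\le e_j\,(E_j-E_{j-2})\le1.3\,\delta y_j.$$
As $y_{j-2}\le10^{-4}y_j$, adding up these differences gives
\begin{equation}
\tfrac12\,\delta y_j\le e_j\,(E_j-E_{j_0})\le2\,\delta y_j\qquad(j_0<j\le j_1,\ j\text{ odd}).\label{eq:osc}
\end{equation}
The signs $e_j$ alternate along the odd integers, and $\delta y_j\to\infty$ uniformly as $M\to\infty$. So on a logarithmic scale the graph of $f^\tau$ swings far to either side of a line of slope one, about $M$ times.

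It remains to check that this is a statement about the flow, and does not rely on our extension of the return map into the window. Let
$$W=[R_0-e^{-y_{j_0}},\ R_0-e^{-y_{j_1}}].$$
If $t<\tau$ is not a record for $c$, then $f^t(W)\subset V_t$ misses the window by subsection~\ref{sec:window}. If it is a record for $c$, then by \eqref{eq:depth} the distance from $f^t(W)$ to both ends of $V_t$ is at least $|V_t|e^{-2y_{j_1}}$. This is much larger than $b$, by \eqref{eq:big} and $y_{j_1}=o(\tau)$. As $c\notin V_t$, the arc $f^t(W)$ again misses the window.

Thus {\em the orbits of $Y^M$ from $W$ make $\tau$ returns to $\Sigma$, given by $f$, and at the last of these they are in the interior of the window}. They meet no stable separatrix of a saddle on the way.

\subsection{Passage through the two saddle-nodes}\label{sec:lips}

The fields $Y^M$ lie in a compact subset of our affine family. Passing to a subsequence, we suppose that they converge to a field $Y^\infty$, for which $\mu_\pm=\sigma_Q=0$.

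We use the finitely smooth normal form of Ilyashenko and Yakovenko \cite{IY}. Near an elementary saddle-node, a smooth finite-parameter family of planar vector fields is orbitally equivalent, by a change of coordinates that is $C^2$ in the variables and parameters, to
\begin{equation}
\dot\xi=\frac{\xi^2+\nu}{1+\kappa\xi},\qquad\dot\zeta=\mp\zeta,\label{eq:nf}
\end{equation}
where $\nu$ and $\kappa$ are functions of the parameters. We apply this at $Q_-$ and $Q_+$ to the affine family near $Y^\infty$, obtaining parameters $\nu_-$ and $\nu_+$. These unfold the saddle-nodes in the same way as $\mu_\pm$; that is, they are positive multiples of them.

In each chart take a box $|\xi|\le\xi_0$, $|\zeta|\le\zeta_0$, with $\zeta$ increasing to the right. Let $\Sigma_-$ be the entrance side $\xi=-\xi_0$ of the box at $Q_-$, and $\Sigma_+$ the exit side $\xi=\xi_0$ of the box at $Q_+$. Orbits in the interior of a node sector tend to the saddle-node tangentially to the $\xi$-axis. So for $\xi_0$ small enough, the two separatrices of $S_2$ concerned cross the interiors of $\Sigma_-$ and $\Sigma_+$. The transition from the exit of the first box to the entrance of the second has the form
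$$\zeta\mapsto\beta+\gamma\zeta+O(\zeta^2),\qquad\gamma>0.$$
On $\mu_\pm=0$, the offset $\beta$ is a non-zero multiple of $\sigma_Q$. Since $\Theta$ is a submersion, $(\nu_-,\nu_+,\beta)$ can be varied independently near each $Y^M$ with $M$ large.

For $\nu>0$, the time for \eqref{eq:nf} to cross its box is
$$\omega(\nu)=\frac{2}{\sqrt\nu}\arctan\frac{\xi_0}{\sqrt\nu}\sim\frac{\pi}{\sqrt\nu},$$
and $\zeta$ is multiplied by $e^{\mp\omega(\nu)}$. Thus, with $\omega_\pm=\omega(\nu_\pm)$, the transition from $\Sigma_-$ to $\Sigma_+$ is
\begin{equation}
\zeta\mapsto e^{\omega_+}\beta+\gamma\,e^{\omega_+-\omega_-}\zeta+O(e^{\omega_+-2\omega_-}).\label{eq:lips}
\end{equation}

Now fix $M$, and let $\mathcal A(\zeta)=\lambda_0+\lambda_1\zeta$ be any affine map with $\lambda_1>0$. Let $\gamma_M$ be the value of $\gamma$ at $Y^M$. Let $\nu_\pm$ tend to $0$ from above, subject to
$$\omega_+-\omega_-=\log(\lambda_1/\gamma_M),\qquad\beta=\lambda_0e^{-\omega_+}.$$
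Then \eqref{eq:lips} converges to $\mathcal A$. So {\em there is a sequence of fields in our family, converging to $Y^M$, whose transitions from $\Sigma_-$ to $\Sigma_+$ converge to $\mathcal A$}. The convergence is uniform on any compact interval in the interior of $\Sigma_-$ that $\mathcal A$ maps into the interior of $\Sigma_+$.

\subsection{Closing the orbits}

For $Y^M$, let $\psi_+$ be the transition from $\Sigma_+$ to $\Sigma$ that passes $S_2$ once. It maps a one-sided neighbourhood of the stable separatrix of $S_2$ onto a left neighbourhood of $R$, of size bounded below independently of $M$. For $M$ large this contains $I^{j_0}$. Let $\psi_-$ be the transition from the interior of the window in $\Sigma$ to $\Sigma_-$. It passes $S_1$ and $S_2$ once each, and $h$ is uniformly bi-Lipschitz on the window. Since $\rho_1=\rho_2=1$, Appendix A gives $\psi_\pm'\asymp1$.

Put
$$\Phi=\psi_-\circ f^\tau\circ\psi_+,\qquad\zeta_*=\psi_+^{-1}(R_0),\qquad\zeta_j=\psi_+^{-1}(R_0-e^{-y_j}).$$
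The map $\Phi$ is defined on $[\zeta_{j_0},\zeta_*]$, because $V_\tau$ is inside the window. On $J=[\zeta_{j_0},\zeta_{j_1}]$ it is the true transit map of $Y^M$ from $\Sigma_+$ to $\Sigma_-$, by subsection~\ref{sec:transit}.

Let $\mathcal A$ be the affine map of slope $e^{-E_{j_0}}$ with $\mathcal A(\Phi(\zeta_*))=\zeta_*$. Then
\begin{equation}
\frac{\zeta_*-\mathcal A(\Phi(\zeta_j))}{\zeta_*-\zeta_j}=\exp\big(E_j-E_{j_0}+O(1)\big).\label{eq:quotient}
\end{equation}
For $j=j_0$ this shows that $\mathcal A(\Phi(J))$ is within $O(e^{-y_{j_0}})$ of $\zeta_*$, so it lies in the interior of $\Sigma_+$. For $j>j_0$ and $M$ large, \eqref{eq:osc} shows that the quotient \eqref{eq:quotient} is alternately greater and less than $1$. Hence $\mathcal A(\Phi(\zeta))-\zeta$ takes non-zero values of alternating sign at $M-1$ or more successive points of $J$.

Take the sequence of fields provided by subsection~\ref{sec:lips} for this $\mathcal A$. The orbit segments of $Y^M$ from $J$ to $\Sigma_-$ form a compact set without equilibria, and do not cross $\Sigma_+$ again. So the transit maps of the perturbed fields are defined on $J$ and converge uniformly to $\Phi$. Their first return maps to $\Sigma_+$ are therefore defined on $J$ and converge uniformly to $\mathcal A\circ\Phi$. Far enough along the sequence, the alternation of signs is inherited, and the return map has at least $M-2$ fixed points in $J$. They belong to distinct periodic orbits.

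Finally, the vector field is analytic. If the fixed points accumulated anywhere in $J$, the return map would be the identity nearby, and by continuation on all of $J$. This contradicts the alternation of signs. So the periodic orbits found are limit cycles.

All the fields used lie in a fixed compact subset of the affine family, and $M$ is arbitrarily large. This proves the theorem.

\section{Consequences for attractors}

Each change of sign of the displacement from positive to negative contains an attracting limit cycle. So the fields constructed have at least $(M-3)/2$ coexisting periodic attractors. These are all parallel and non-contractible, and each makes $\tau+1$ revolutions in $z$ per period. Thus a pair of phase oscillators, with a fixed number of harmonics and bounded coefficients, can have arbitrarily many stable locked states with the same frequency ratio. By \eqref{eq:choices}, the number obtained is proportional to the logarithm of the number of revolutions.

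The fields can be taken arbitrarily close to $Y^\infty$. So there is a trigonometric polynomial vector field every neighbourhood of which, among the fields of degree at most $d$, contains fields with arbitrarily many limit cycles. The planar bound is commonly approached by proving finite cyclicity locally and then using compactness \cite{R}. On the torus the local statement is false.

None of the orbits that we have used enters a small disc around the centre inside the loop of $P$. That disc can be replaced by any compact surface with one boundary circle, and the $X_j$ extended over it arbitrarily. The second statement of the theorem therefore holds on every closed analytic surface that contains a torus with a hole, in particular on every orientable one other than the sphere.

\section{Conclusion}

We have shown that the number of limit cycles of a trigonometric polynomial vector field on the torus is not bounded in terms of its degree. Two ingredients are responsible. A Cherry flow brings its gap past the same two saddles at arbitrarily many different scales, so finitely many parameters produce a transit map with arbitrarily many oscillations. Two slow passages through saddle-nodes, with independently adjustable durations, then undo the contraction accumulated in the transit without removing the oscillations.

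The first ingredient needs non-trivial recurrence, so the argument says nothing about the planar problem. We have not determined the least degree for which the bound fails. Our examples have equilibria, and we do not know whether there is a bound for trigonometric polynomial vector fields without them.

\section*{Appendix A: Passage near a saddle}

We recall the classical estimates for the transition map $D$ past a saddle with ratio $\rho$ near $1$, with a proof that makes their uniformity evident. They are
$$D(s)\asymp s^\rho,\qquad D'(s)\asymp s^{\rho-1},\qquad \left|\frac{D''(s)}{D'(s)}\right|=O\Big(\frac1s\Big),$$
where $s$ is the distance from the stable separatrix at entry.

Straighten the separatrices, divide by a positive function, and rescale. The field becomes
$$\dot x=x,\qquad\dot y=-(\rho+g(x,y))\,y$$
on the unit square, with $g(0,0)=0$ and $|g|\le\rho/2$. The $C^2$ norms of $g$ and of the coordinate change are bounded uniformly over a neighbourhood of the given field. Consider the orbit from $(s,1)$ to $(1,D(s))$, and use $t=\log x$ as time. Along it, $\int x\,dt\le1$ and $\int y\,dt\le2/\rho$. Since $g=O(x+y)$, integrating $\frac{d}{dt}\log y=-\rho-g$ gives $\log D=\rho\log s+O(1)$.

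The variational equation gives
$$\frac{d\log D}{d\log s}=(\rho+g(s,1))\exp\Big(-\int y\,g_y\,dt\Big)\asymp1 ,$$
and hence the estimate for $D'$. The same formula shows that $\partial\log y/\partial\log s$ is bounded at all intermediate times. So the derivative with respect to $\log s$ of the logarithm of the right-hand side is $O(1)+O(\int y\,dt)=O(1)$. This gives the estimate for $D''$.

Away from the saddles, transition maps are diffeomorphisms with uniform $C^2$ bounds. Estimates \eqref{eq:crude}, \eqref{eq:fine} and \eqref{eq:nonlin} follow by the chain rule.

\section*{Appendix B: Realisation of the prescribed positions}

We prove that $u$ can be chosen to satisfy \eqref{eq:semi}. Fix $\delta$ and $b$. Choose lifts of $p,n,c,R_0$ to $\R$ that depend continuously on $u$, with $R_0$ bounded, and lift $G$ so that $G(R_0)=c$. The lift $G$ depends continuously on $u$.

For the model, $p$, $n$ and $c$ are obtained by pulling back fixed points through the shears and at most two loop blocks. So the lifts can be chosen with $(p,n,c)-u$ bounded by a constant independent of $u$ and $r$. Increasing the constant by $1$, the same holds on any given cube for close enough $Y_j$ and small $\delta,b$.

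For $k\ge1$ define
$$H_k(x)=\frac1k\sum_{i=0}^{k-1}\big(G^i(x)-G^i(R_0)\big).$$
It is continuous in $(u,x)$ and non-decreasing in $x$. It satisfies $H_k(x+1)=H_k(x)+1$, $H_k(R_0)=0$ and $|H_k(x)-(x-R_0)|\le1$. Thus the map
$$u\mapsto\big(H_k(p)-\theta_P,\ H_k(n)-\theta_N,\ H_k(c)+\alpha\big)$$
is within a bounded distance of the identity. We choose the cube $\mathcal U$, centred at $0$, to have half-width larger than this bound. By the Poincar\'e--Miranda theorem the map has a zero $u^k\in\mathcal U$.

At $u^k$ we have $H_k(c)=(G^k(R_0)-R_0)/k=-\alpha$. For a non-decreasing lift of degree one, $(G^k(x)-x)/k$ is within $1/k$ of the rotation number for every $x$. So the rotation number of $G$ is $-\alpha+O(1/k)$, and
$$H_k(G(x))-H_k(x)=\frac{G^k(x)-x}{k}=-\alpha+O(1/k).$$

Let $u$ be a limit point of the $u^k$. By continuity, the corresponding $G$ has rotation number $-\alpha$. This is irrational, so there is a continuous non-decreasing $\Pi$ of degree one with $\Pi\circ G=\Pi-\alpha$ and $\Pi(R_0)=0$. Since $G(V_0)=\{c\}$, we have $\Pi(V_0)=0$ and $\Pi(c)=-\alpha$.

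Suppose $i-j\alpha<\theta_P$, with $i\in\Z$ and $j\ge0$. At $u^k$,
$$H_k(G^j(R_0)+i)=i-j\alpha+O(j/k)<H_k(p)$$
for $k$ large, so $G^j(R_0)+i<p$. Passing to the limit and applying $\Pi$ gives $i-j\alpha\le\Pi(p)$. Similarly $i-j\alpha>\theta_P$ implies $i-j\alpha\ge\Pi(p)$. These numbers are dense in $\R$, so $\Pi(p)=\theta_P$. The same argument gives $\Pi(n)=\theta_N$.

\section*{Appendix C: Records for the golden mean}

We use standard facts about the continued fraction of $\alpha$. Write $\|\cdot\|$ for distance to $\Z$ and $\{\cdot\}$ for fractional part. We have $q_k\alpha\equiv(-1)^k\alpha^{k+1}$ modulo $1$. The successive minima of $\{t\alpha\}$, $t\ge1$, occur at the $q_k$ with $k$ even, and those of $\{-t\alpha\}$ at the $q_k$ with $k$ odd. Also
\begin{equation}
\|t\alpha\|\ge\frac1{3t}\qquad(t\ge1).\label{eq:dioph}
\end{equation}
The points $t\alpha$, $0\le t<q_k$, are within $1/q_k$ of distinct multiples of $1/q_k$, so they meet every closed arc of length $3/q_k$. Taking the least $q_k\ge3/\ell$, we find that
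\begin{equation}
\text{every closed arc of length $\ell$ contains some $t\alpha$ with }0\le t\le6/\ell.\label{eq:dense}
\end{equation}

For (a), let $\ell$ be the length of the sub-arc with ends $t\alpha$ and $t'\alpha$. Then $t\le6/\ell$ by \eqref{eq:dense}, and $\ell\ge1/(3(t'-t))$ by \eqref{eq:dioph}. So $t\le18(t'-t)$, as claimed. This applies to successive records on the same side of the same point, so their number up to time $\tau$ is $O(\log\tau)=O(M)$.

For (b), $t\alpha$ is a new closest approach to $-\alpha$ on one side precisely when $(t+1)\alpha$ is a new closest approach to $0$ on that side.

For (c), the first left record for $p$ is $0=s_1$, and the first two for $n$ are $0$ and $1=s_2$. Suppose $s_i$ is a left record. The arc from $s_i\alpha$ to the corresponding $\theta_P$ or $\theta_N$ has length
$$\ell=\sum_{j\ge i,\ e_j=e_i}\alpha^{10j+1}\ \in\ (\alpha^{10i+1},\,2\alpha^{10i+1}).$$
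The next left record is $s_i+T$, with $T$ the least positive integer such that $\{T\alpha\}\le\ell$. For $0<T<q_{10i}$ we have $\{T\alpha\}\ge\alpha^{10i-1}>2\alpha^{10i+1}$, whereas $\{q_{10i}\alpha\}=\alpha^{10i+1}$. So $T=T_i$, and $s_i+T_i$ is the next $s_j$ with $e_j=e_i$.

Finally, suppose $\theta_P$ or $\theta_N$ were equal to $t\alpha$. For large $i$ of the corresponding sign, \eqref{eq:dioph} would give $\ell\ge1/(3s_i)\ge16/T_i$. But $\ell<2\alpha^{10i+1}<2/T_i$. So neither lies on the forward orbit of $0$, and nor does $-\alpha$, by irrationality.

\section*{Appendix D: Means of small powers}

Let $\operatorname{d}$ be the distance to a set of two points on the circle. Let $U$ be an arc, $d_U$ the maximum of $\operatorname{d}$ on $U$, and $0\le\epsilon\le\frac12$. We show that
$$\frac1{|U|}\int_U\operatorname{d}^{-\epsilon}\le16\,d_U^{-\epsilon},\qquad\frac1{|U|}\int_U\operatorname{d}^{\,\epsilon}\ge\frac1{16}\,d_U^{\,\epsilon}.$$
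The first inequality is clear if $\operatorname{d}\ge d_U/2$ throughout $U$. Otherwise $|U|\ge d_U/2$. Since $\operatorname{d}$ has slope $\pm1$ and takes each value at most four times,
$$\int_U\operatorname{d}^{-\epsilon}\le4\int_0^{d_U}x^{-\epsilon}\,dx\le8\,d_U^{1-\epsilon}\le16\,|U|\,d_U^{-\epsilon}.$$
The second inequality follows from the first by the Cauchy--Schwarz inequality.

The same proof applies to each of $a_p,a_n,1-a_p,1-a_n$ on an arc not containing $p$ or $n$. Consider a product of powers of these four functions, with exponents of modulus at most $\frac18$. By H\"older's inequality, its mean is at most a constant times the product of the same powers of their maxima. Applying this to the reciprocal and using Cauchy--Schwarz gives the matching lower bound.

\end{document}
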